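# Sharp criteria for equidistribution and Birkhoff genericity on analytic manifolds, for all weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study translates of an analytic submanifold of $\mathbb R^n$, possibly degenerate, under a weighted diagonal flow on $\mathrm{SL}_{n+1}(\mathbb R)/\mathrm{SL}_{n+1}(\mathbb Z)$. In every dimension and for every choice of positive weights, we give necessary and sufficient conditions for equidistribution, and for Birkhoff genericity of almost every point. In particular, either almost every point of the manifold is generic, or no point of its affine span is. For equal weights this settles the two cases left open by Shah and Yang: the critical exponent, and subspaces that are Liouville over a number field.

## 1. Results

Let $n\ge2$, $d=n+1$, $G=\mathrm{SL}_d(\mathbb R)$, $\Gamma=\mathrm{SL}_d(\mathbb Z)$ and $X=G/\Gamma$, with invariant probability measure $\mu_X$. Coordinates on $\mathbb R^d$ are numbered $0,\dots,n$. Fix weights $r_1,\dots,r_n>0$ with sum $1$, and put $\rho=\min r_j$. For $x\in\mathbb R^n$ let $\tilde x=(1,x)$, and set
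$$a_t=\operatorname{diag}(e^t,e^{-r_1t},\dots,e^{-r_nt}),\qquad Y_x=\sum_jx_jE_{0j},\qquad u(x)=\mathrm{Id}+Y_x .$$
Call $x$ *generic* if $\frac1T\int_0^Tf(a_tu(x)\Gamma)\,dt\to\mu_X(f)$ for all $f\in C_c(X)$.

Let $\phi:B\to\mathbb R^n$ be a nonconstant real-analytic map on a connected open subset of a Euclidean space, and let $L$ be the affine span of $\phi(B)$. Let $\lambda$ be an absolutely continuous probability measure on $B$, and let $\mu_t$ be its image under $s\mapsto a_tu(\phi(s))\Gamma$.

### Previous results

*Equidistribution.* When $L=\mathbb R^n$, Shah [S2, S3] proved $\mu_t\to\mu_X$ for all weights. For planar lines and equal weights, Kleinbock, de Saxcé, Shah and Yang [KSSY] found sharp criteria for non-escape of mass, equidistribution, and equidistribution on average. They deduced that almost no point of an irrational line is Dirichlet improvable, and they proposed the weighted problem. Shah and Yang [SY1] obtained sharp criteria for non-escape and equidistribution for all $n$ and $L$, again with equal weights. For certain Diophantine planar lines and certain weights there are effective results [CY, Y]. We do not obtain rates.

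*Genericity.* Lebesgue-almost every point of $\mathbb R^n$ is generic for any given weights; see [KSW]. Solan and Wieser [SW] treated nondegenerate curves for flows with abelian horosphere, which here means equal weights, and asked about the non-abelian case.

The best result for degenerate manifolds is due to Shah and Yang [SY2]. It concerns affine subspaces and equal weights. Let $\omega(L)$ be the Diophantine exponent of $L$, defined below. They prove that almost every point of $L$ is generic provided that $\omega(L)<n$ and that $L$ is not approximable to every polynomial order by certain subspaces defined over a number field. They leave open both the case $\omega(L)=n$ and this Liouville case.

### New results

Fix a closed ball $L_0$ of positive radius in $L$, and write $\|f\|_L=\max_{L_0}|f|$. A *field matrix* is an integer $d\times d$ matrix whose minimal polynomial is irreducible over $\mathbb Q$ and has degree at least $2$. For $t,C>0$ consider three conditions.

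**(V)** Some nonzero $(p,q)\in\mathbb Z\times\mathbb Z^n$ satisfies
$$|q_j|\le Ce^{r_jt}\quad(1\le j\le n),\qquad \|p+q\cdot x\|_L\le Ce^{-t}.$$

**(S)** $L$ is a line, $d$ is even, and some nonzero skew-symmetric integer matrix $\Omega$ satisfies, for $1\le j,k\le n$,
$$|\Omega_{0j}|\le Ce^{(1-r_j)t},\qquad \|\Omega_{jk}+\Omega_{0j}x_k-\Omega_{0k}x_j\|_L\le Ce^{-(r_j+r_k)t}.$$

**(F)** For some field matrix $M$, every entry of $N=a_tu(x)Mu(-x)a_{-t}$ has $\|\cdot\|_L\le C$.

Explicitly, with $\ell_j(x)=(\tilde xM)_j$, the entries of $N$ are, for $j,k\ge1$,
$$\begin{aligned}N_{00}&=\ell_0,&N_{0j}&=e^{(1+r_j)t}(\ell_j-x_j\ell_0),\\ N_{k0}&=e^{-(1+r_k)t}M_{k0},&N_{kj}&=e^{(r_j-r_k)t}(M_{kj}-M_{k0}x_j).\end{aligned}\tag{1}$$

A condition *recurs* if, for some fixed $C$, it holds for arbitrarily large $t$. We call $L$ *extremal* (for the given weights) if, for every $\varepsilon>0$, (V) with $C=e^{-\varepsilon t}$ fails for all large $t$.

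**Theorem 1.** *We have $\mu_t\to\mu_X$ if and only if none of (V), (S), (F) recurs. The family $(\mu_t)_{t\ge0}$ is tight if and only if, for some $C>0$, (V) fails for all large $t$.*

**Theorem 2.** *The following are equivalent.*

1. *$\phi(s)$ is generic for almost every $s\in B$.*
2. *At least one point of $L$ is generic.*
3. *$\frac1T\int_0^T\mu_t\,dt\to\mu_X$.*
4. *$L$ is extremal and, for each $C$, the set of $t$ at which (F) holds has density zero.*

Condition (F) can often be removed or simplified. Call $L$ *arithmetic* if, for some divisor $m\ge2$ of $d$, the vectors $\tilde x$, $x\in L$, lie in a subspace of dimension $d/m$ defined over a real number field of degree $m$.

**Proposition 3.** *(a) If (F) recurs, then the smallest weight occurs at least twice, and $d=mk$ for some integers $m\ge2$ and $k\ge\dim L+1$.*

*(b) Suppose the weights are equal and $L$ lies in no rational hyperplane. If (F) recurs, then $L$ is arithmetic. If $L$ is arithmetic, then (F) holds for all $t>0$ with a fixed $C$.*

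Thus, if the smallest weight occurs only once, almost every $\phi(s)$ is generic exactly when $L$ is extremal. If $L=\mathbb R^n$, almost every $\phi(s)$ is generic, whatever the weights.

Let $\omega(L)$ be the supremum of those $\omega$ for which $\|p+q\cdot x\|_L\le|q|^{-\omega}$ has infinitely many integer solutions with $q\ne0$.

**Corollary 4.** *For equal weights, $\phi(s)$ is generic for almost every $s$ if and only if $\omega(L)\le n$ and $L$ is not arithmetic.*

This settles both open cases of [SY2], and extends that theorem from subspaces to analytic manifolds.

Call $x$ *Dirichlet improvable* for the given weights if, for some $\delta<1$ and all large $t$, the system $|p+q\cdot x|\le\delta e^{-t}$, $|q_j|\le\delta e^{r_jt}$ has a nonzero integer solution.

**Corollary 5.** *Let $L$ be a hyperplane, and let the weights be arbitrary. Then (S) and (F) do not recur. If $L$ is not defined over $\mathbb Q$, then $\mu_{t_i}\to\mu_X$ along some sequence $t_i\to\infty$. In that case, for almost every $s$, the forward orbit of $u(\phi(s))\Gamma$ is dense and $\phi(s)$ is not Dirichlet improvable.*

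For example, take the line $y=ax+b$ with $a\neq0$, and write $\langle\cdot\rangle$ for the distance to $\mathbb Z$. Then
$$\mu_t\to\mu_X\iff q^{1/\rho}\max(\langle qa\rangle,\langle qb\rangle)\to\infty\quad(q\to\infty).$$
The case $\rho=1/2$ is the criterion of [KSSY, Theorem 1.2]. Almost every point of the line is generic if and only if the same holds with every exponent larger than $1/\rho$.

### Method

Limit measures are invariant under transvections. We use this in place of the geometric invariant theory of [KSSY, SY1]. The symplectic and number-field obstructions were found, for equal weights, in [SY1].

For Theorem 2 we localize at the scale used in [SW], and we use a correlation estimate as in [CE]. The critical exponent is handled by a density argument in the parametric geometry of numbers of [SS] (Lemma 9). The Liouville case is handled by a separation and Borel–Cantelli argument (Section 8, Step 2).

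## 2. Notation and quoted results

We let $G$ act on $\bigwedge^k\mathbb R^d$, on covectors, on alternating forms by $g\cdot\Omega=g^{-\top}\Omega g^{-1}$, and on matrices by conjugation. The derived action is written $Y\cdot v$. The symbol $|v|$ denotes the supremum norm in the standard basis. Put
$$H_t(v)=\max_{x\in L_0}|a_tu(x)\cdot v|.$$
The inequalities in (V), (S) and (F) each say that $H_t(v)\le C$.

The coordinates of $u(x)\cdot v$ are affine in $x$, except for matrices, where they have degree at most two. Hence changing $L_0$ changes $H_t$ by a bounded factor.

Each coordinate of $a_tv$ depends on $t$ through a factor $e^{\chi t}$; we call $\chi$ its *exponent*. For $\bigwedge^k\mathbb R^d$ with $1\le k\le n$, and for alternating forms,
$$\rho\le|\chi|\le1.\tag{2}$$

A *family* is one of the following countably many $\Gamma$-invariant sets:

- $\mathcal D$, the nonzero products $v_1\wedge\dots\wedge v_k$ with $v_i\in\mathbb Z^d$ and $1\le k\le n$;
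- $\mathcal O_P$, the field matrices with a given minimal polynomial $P$;
- $\mathcal S_D$, the integral alternating forms with a given determinant $D\ne0$.

Put
$$\Delta(t)=\min_{w\in\mathcal D}H_t(w),\qquad \Delta_1(t)=\min_{v\in\mathbb Z^d\setminus0}H_t(v).$$
The function $\log\Delta_1$ is $1$-Lipschitz. Extremality means $\liminf t^{-1}\log\Delta_1(t)\ge0$.

Besides the classical theorems of Minkowski and Mahler, we use four results.

**(T1)** (Ratner [R]; Shah [S1, Proposition 3.2].) Let $U$ be a one-parameter unipotent subgroup of $G$. Each orbit $Ug\Gamma$ is equidistributed in a closed finite-volume orbit $gH\Gamma$. Here $H\supset g^{-1}Ug$ is connected, and its Lie algebra is defined over $\mathbb Q$.

**(T2)** (See [Ka, Theorem 1.5].) An irreducible Lie subalgebra of $\mathfrak{sl}_d(\mathbb C)$ containing a nilpotent matrix of rank one is either $\mathfrak{sl}_d(\mathbb C)$ or the symplectic algebra of a nondegenerate alternating form.

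**(T3)** ([KM, Lemma 3.1, Proposition 3.4].) Fix a finite-dimensional space of analytic functions of one real variable. Every point has a neighbourhood $V$, with constants $c,\alpha>0$, on which each maximum $F$ of finitely many absolute values of these functions is *good*. This means that
$$|\{s\in J:F(s)<\varepsilon\sup\nolimits_JF\}|\le c\,\varepsilon^\alpha|J|$$
for all intervals $J\subset V$ and all $\varepsilon>0$.

**(T4)** ([KM, Theorem 5.2].) Let $h:3^dJ\to\mathrm{GL}_d(\mathbb R)$ be continuous, where $3^dJ$ is the concentric dilate of an interval $J$. Suppose that for every nonzero decomposable integral multivector $w$ of degree $1,\dots,d$, the function $|h(s)w|$ is good on $3^dJ$ and has supremum at least $\eta>0$ on $J$. Then
$$|\{s\in J:\ |h(s)v|<\varepsilon\text{ for some }v\in\mathbb Z^d\setminus0\}|\ll_{d,c,\alpha,\eta}\varepsilon^\alpha|J|.$$

Finally, let $r_*$ be the largest $r_j$ such that $x_j$ is nonconstant on $L$, and put $\kappa=1+r_*$.

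## 3. Necessity

Let $\vec L$ be the direction space of $L$. For $y\in\vec L$ put $y^{(t)}=(e^{(1+r_j)t}y_j)_j$. Differentiating the polynomial $x\mapsto a_tu(x)\cdot v$ in the direction $y$ gives
$$|Y_{y^{(t)}}\cdot(a_tu(x)\cdot v)|\ll|y|\,H_t(v)\qquad(x\in L_0).\tag{3}$$

**Lemma 6.** *Fix $C$, and let $\mathcal T$ be the set of times at which (V), (S) or (F) holds. There is a closed null set $Z\subset X$ with the following property. If $f\in C_c(X\setminus Z)$, then $f(a_tu(x)\Gamma)=0$ for all large $t\in\mathcal T$ and all $x\in L_0$.*

*Proof.* Choose $y\in\vec L$ with $y_j\ne0$ for some $j$ with $r_j=r_*$. Then $e^{-\kappa t}y^{(t)}$ tends to some $y^\infty\ne0$.

Let $Z$ consist of those $g\Gamma$ for which $|g\cdot v|\le C$ and $Y_{y^\infty}\cdot(g\cdot v)=0$, for some nonzero integer vector, nonzero integral alternating form, or field matrix $v$. By discreteness, $Z$ is closed. The conjugates of $Y_{y^\infty}$ span $\mathfrak{sl}_d$, and none of these $v$ is $G$-fixed. So each $v$ confines $g$ to a proper subvariety, and $Z$ is null.

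By (3), if $t_i\to\infty$ in $\mathcal T$ and $x_i\in L_0$, then every limit point of $a_{t_i}u(x_i)\Gamma$ lies in $Z$. ∎

Choose $L_0$ with $\lambda(\phi^{-1}L_0)\ge1/2$. In Lemma 6 we may take $0\le f\le1$ with $\mu_X(f)$ arbitrarily close to $1$. Then $\mu_t(f)\le1/2$ for large $t\in\mathcal T$. Hence $\mu_t\not\to\mu_X$ if $\mathcal T$ is unbounded.

If $\mathcal T$ has positive upper density, the same functions show that the averages of $\mu_t$ do not converge to $\mu_X$, and that no point of $L_0$ is generic. The ball $L_0$ may be taken arbitrarily large.

If $L$ is not extremal, then $\Delta_1(t_i)\le e^{-\varepsilon t_i}$ for some $\varepsilon>0$ and $t_i\to\infty$. So (V) holds with $C=1$ on $\bigcup[t_i,(1+\varepsilon)t_i]$, a set of positive upper density.

This proves $(2)\Rightarrow(4)$ and $(3)\Rightarrow(4)$ in Theorem 2, and necessity in the first part of Theorem 1. Necessity in the second part is Mahler's criterion. The implications $(1)\Rightarrow(2)$ and $(1)\Rightarrow(3)$ in Theorem 2 are immediate.

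We record one more consequence of (3). Suppose $t_i\to\infty$ and $H_{t_i}(v_i)$ is bounded, and fix $x\in L_0$. Along a subsequence, $a_{t_i}u(x)\cdot v_i\to v_\infty$, and the spaces $\{y^{(t_i)}:y\in\vec L\}$ converge to a space $\Xi$. Since $|y|\le e^{-t}|y^{(t)}|$,
$$\dim\Xi=\dim L,\qquad Y_\eta\cdot v_\infty=0\quad\text{for all }\eta\in\Xi.\tag{4}$$
We regard $\eta\in\mathbb R^n$ as the row vector $(0,\eta)$, so that $Y_\eta=e_0\eta$.

## 4. Reduction to curves

The hypotheses of the remaining implications depend only on $L$. We claim that it suffices to treat curves with affine span $L$.

Take a path in $B$ through points whose images span $L$, and approximate it by a polynomial path $y_0+\gamma(s)$ with $\gamma(0)=0$. The derivatives of $\phi(y_0+\gamma(s))$ at $s=0$ span $\vec L$. This is the nonvanishing at $y_0$ of a determinant analytic in $y$. So, for almost every $y\in B$, the germ $s\mapsto\phi(y+\gamma(s))$ has affine span $L$.

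For $\psi\in C_c(B)$, bounded measurable $F$, and small $\eta>0$,
$$\int F\psi=\int\frac1\eta\int_0^\eta(F\psi)(y+\gamma(s))\,ds\,dy .$$
By dominated convergence and approximation of densities in $L^1$, this transfers tightness, convergence along a given sequence of times, and almost-everywhere statements from curves to $\phi$.

So let $\phi$ be a curve. Define $\xi_j(s)=\phi_j'(s)$ if $r_j=r_*$, and $\xi_j(s)=0$ otherwise. The zeros of $\xi$ are isolated. By approximation in $L^1$ again, we may assume that $\lambda$ is normalized Lebesgue measure on a compact interval $I$ such that:

- $\xi$ does not vanish on $I$;
- (T3) applies on $3^dI$ to all polynomials of degree at most $6d$ in the $\phi_j$ and $\phi_j'$.

We enlarge $L_0$ to contain $\phi(I)$. Implied constants may depend on these choices. Write
$$Y(s)=Y_{\xi(s)},\quad g(t,s)=a_tu(\phi(s)),\quad\Lambda(t,s)=g(t,s)\mathbb Z^d,\quad H_{t,J}(v)=\sup_{s\in J}|g(t,s)\cdot v|.$$

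For affine functions, the supremum over $\phi(I)$ is comparable to $\|\cdot\|_L$. So $H_{t,I}\asymp H_t$ on $\mathcal D$ and on $\mathcal S_D$.

By Taylor's formula there is $c_0>0$ such that, for $t\ge0$ and $s,\ s+he^{-\kappa t}\in I$,
$$g(t,s+he^{-\kappa t})=u\big(h\xi(s)+O(e^{-c_0t}(|h|+h^2))\big)\,g(t,s).\tag{5}$$

## 5. The obstructions

### Field matrices

**Lemma 7.** *Fix $P$. Let $t$ be large, let $M\in\mathcal O_P$, and suppose $H=H_{t,I}(M)$ satisfies $H^d\le e^{t/2}$. Then there is a real root $\theta$ of $P$ such that, with $x_0=1$,*
$$|M_{k0}|\ll He^{(r_k-r_*)t}\quad(k\ge1),\qquad\|\ell_j-\theta x_j\|_L\ll H^de^{-t}\quad(j\ge0).\tag{6}$$
*Moreover $H_t(M)\ll H^d$. The constants may depend on $P$.*

*Proof.* We have $H\gg1$, because $M$ has an eigenvalue of modulus at least $1$.

Choose a nonconstant coordinate $x_j$ with $r_j=r_*$. Comparing the entry $N_{kj}$ in (1) at two points of $\phi(I)$ gives the first bound in (6). Therefore, on $\phi(I)$,
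$$Ne_0=\ell_0e_0+O(He^{-\kappa t}).$$
Since $P(N)=0$, it follows that $|P(\ell_0)|\ll H^de^{-\kappa t}$.

The roots of $P$ are simple, $\ell_0$ is real, and $I$ is connected. So a single real root $\theta$ satisfies $\|\ell_0-\theta\|_L\ll H^de^{-\kappa t}$.

Now use the identity
$$\ell_j-\theta x_j=e^{-(1+r_j)t}N_{0j}+x_j(\ell_0-\theta).$$
Its left side is affine, so evaluating on $\phi(I)$ gives
$$\|\ell_j-\theta x_j\|_L\ll H^de^{-(1+\min(r_j,r_*))t}.$$
This proves (6). If $r_j\le r_*$, the same identity on $L_0$ gives $\|N_{0j}\|_L\ll H^d$. If $r_j>r_*$, then $x_j$ is constant, so $N_{0j}$ is affine on $L$. All other entries are affine too. Hence $H_t(M)\ll H^d$. ∎

*Proof of Proposition 3.* Suppose $H_{t_i}(M_i)\le C$ with $t_i\to\infty$. The eigenvalues of $M_i$ are bounded. So we may assume that the minimal polynomial $P$, of degree $m$, is fixed. The characteristic polynomial is then $P^{d/m}$.

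(a) Let $N$ be the limit matrix in (4). It is diagonalizable over $\mathbb C$, with eigenspaces of dimension $d/m$. It commutes with $e_0\eta$ for all $\eta\in\Xi$. Hence $Ne_0=\theta e_0$ and $\eta N=\theta\eta$ for a single $\theta$.

All $\eta\in\Xi$ vanish on $e_0$. Since $N$ is diagonalizable, some left $\theta$-eigenvector does not. Thus $d/m\ge\dim L+1$.

Suppose now that the smallest weight, say $r_n$, occurs once. Let $M=M_i$ with $i$ large. If $r_*>r_n$, the first bound in (6) gives $M_{n0}=0$. If $r_*=r_n$, then $x_n$ is the only nonconstant coordinate, and the bound on $\ell_0-\theta$ gives $M_{n0}=0$.

By (1), $|M_{nj}|\le Ce^{(r_n-r_j)t_i}<1$ for $1\le j<n$, so these entries vanish. Then the integer $M_{nn}$ is an eigenvalue of $M$, which is impossible.

(b) For equal weights, (1) and (6) bound all entries of $M_i$. So we may assume that $M_i=M$ and $\theta$ are fixed. By (6), $\tilde xM=\theta\tilde x$ on $L$. This eigenspace has dimension $d/m$ and is defined over $\mathbb Q(\theta)$. Hence $L$ is arithmetic.

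Conversely, let $W$ be a subspace as in the definition of arithmetic, defined over $\mathbb Q(\theta)$ of degree $m$. The sum of its $m$ conjugates $\sigma W$ is rational. It is the whole space, since $L$ lies in no rational hyperplane. By dimension, the sum is direct.

The map acting on $\sigma W$ by $\sigma\theta$ is rational. A positive integer multiple of it is a field matrix with $\ell_0$ constant and $\ell_j=x_j\ell_0$ on $L$. By (1), it satisfies (F) for all $t>0$ with a fixed $C$. ∎

### Multivectors

For equal weights, reductions of the following kind appear in [SY1].

**Lemma 8.** *Suppose $L$ lies in no rational hyperplane. Let $w\in\mathcal D$ have degree $k$, and suppose $H_t(w)\le e^{\rho t/2}$ with $t>0$. Then for some $\tau\ge\rho t/4$,*
$$\Delta_1(\tau)\le n\big(e^{-\rho|t-\tau|}H_t(w)\big)^{1/k}.$$

*Proof.* Let $W$ be the subspace represented by $w$. Write $H_\tau(w)=\max(h^+(\tau),h^-(\tau))$. Here $h^+$ uses the Plücker coordinates whose index set contains $0$, and $h^-$ uses the others. The first have positive exponents. The second have negative exponents, do not depend on $x$, and are integers at $\tau=0$.

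If $h^-=0$, then $u(x)w=w$ and $H_t(w)\ge e^{\rho t}$, contrary to hypothesis. If $h^+=0$, then every $\tilde x$, $x\in L$, annihilates $W$, again contrary to hypothesis.

So there is a unique $\tau\in\mathbb R$ with $h^+(\tau)=h^-(\tau)=:h$. By (2),
$$e^{-\max(\tau,0)}\le h\le e^{-\rho|t-\tau|}H_t(w).$$
This gives $\max(\tau,0)+\rho\tau\ge\rho t/2$, and so $\tau\ge\rho t/4$.

Choose an index set $S\not\ni0$ realizing $h^-(\tau)$. Let $\Lambda_w\subset\mathbb Z^d$ be generated by the factors of $w$. The projection of $a_\tau u(x)\Lambda_w$ to $\mathbb R^S$ is independent of $x$ and has covolume $h$. By Minkowski's theorem, some nonzero $v\in\Lambda_w$ has projection of norm at most $h^{1/k}$.

On $a_\tau u(x)W$, each coordinate is a linear combination of the $S$-coordinates. By Cramer's rule the coefficients are, up to sign, ratios of Plücker coordinates. They have modulus at most $1$ for $x\in L_0$. Hence $H_\tau(v)\le kh^{1/k}$. ∎

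If $L$ is extremal, it lies in no rational hyperplane, and
$$\|\tilde xv\|_L\gg|v|^{-4/\rho}\qquad(v\in\mathbb Z^d\setminus0).\tag{7}$$
Indeed, if $\|\tilde xv\|_L\le|v|^{-4/\rho}$, then $H_t(v)\le e^{-\rho t/2}$ at $t=(2/\rho)\log|v|$. By extremality this bounds $|v|$.

**Lemma 9.** *If $L$ is extremal, then $\{t:\Delta(t)\le e^{\sqrt t}\}$ has density zero.*

*Proof.* Let $t\to\infty$ within this set, and take $\tau$ from Lemma 8. Extremality gives $\rho|t-\tau|\le\sqrt t+o(\tau)$, so $|t-\tau|=o(t)$. By the Lipschitz property,
$$\log\Delta_1(t)\le o(t)\quad\text{along this set}.\tag{8}$$

Let $m_1(t)\le\dots\le m_d(t)$ be the successive minima of $\mathbb Z^d$ for the norm $H_t$. Choose an affine basis $(x^i)$ of $L$, and define
$$\iota_t(p,q)=\big((e^t(p+q\cdot x^i))_i,\ (e^{-r_jt}q_j)_j\big).$$
Then $H_t(v)\asymp|\iota_tv|$ on $\mathbb R^d$.

For a nonzero $k$-vector $w$, the function $\log|\iota_tw|$ is a maximum of affine functions of $t$. Their slopes have the form $b-\sum_{j\in S}r_j$, where $b\ge0$ is an integer and $b+|S|=k$. For $1\le k\le n$, all these slopes have modulus at least $\rho$.

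For $k=d$ a slope at least $1$ occurs. This is because the forms $p+q\cdot x^i$, of which there are at least two, can be completed to a basis by some of the $q_j$. Minkowski's second theorem now gives $m_d(t)\gg e^{t/d}$.

Take any $T_i\to\infty$. The functions $\log m_k$ are $1$-Lipschitz. Along a subsequence, $T_i^{-1}\log m_k(T_iy)$ therefore converges uniformly on $[0,1]$ to a function $\psi_k(y)$. We have
$$0\le\psi_1\le\dots\le\psi_d,\qquad\psi_d(y)\ge y/d.$$
So each zero of $\psi_1$ in $(0,1)$ lies in one of the sets $Z_k=\{\psi_k=0<\psi_{k+1}\}$, $1\le k\le n$.

Let $y\in Z_k\cap(0,1)$. On a small closed interval $V$ around $y$, we have $m_k<m_{k+1}$ throughout $T_iV$ for large $i$. The span of vectors realizing the first $k$ minima is then locally constant, hence constant, on $T_iV$. If $w_i$ is its primitive multivector, Minkowski's second theorem gives $m_1\cdots m_k\asymp|\iota_tw_i|$ there.

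Thus $\Psi=\psi_1+\dots+\psi_k$ is a uniform limit on $V$ of convex functions whose slopes have modulus at least $\rho$. Consequently $\Psi$ is convex and is constant on no interval. It has at most two zeros in $V$.

So the points of $Z_k\cap(0,1)$ are isolated, and $\psi_1>0$ outside a countable set. If $\psi_1(y)>0$, then (8) gives $\Delta(T_iy)>e^{\sqrt{T_iy}}$ for large $i$. Dominated convergence completes the proof. ∎

## 6. A local criterion for equidistribution

For $Q\ge2$, let $\mathcal E(Q)\subset I\times X$ be the set of $(s,\Lambda)$ such that $\Lambda$ or its dual $\Lambda^*$ contains a nonzero $v$ with
$$|v|<Q,\qquad|Y(s)\cdot v|<Q^{-2d}.$$
This set is open, and its complement is compact by Mahler's criterion. The next estimate is in the spirit of [BKM].

**Lemma 10.** *If $J\subset I$ is an interval and $H_{t,J}(w)\ge Q^{2d}$ for all $w\in\mathcal D$, then*
$$|\{s\in J:(s,\Lambda(t,s))\in\mathcal E(Q)\}|\ll Q^{-\alpha}|J|.$$

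*Proof.* Put $\Theta(s)=\mathrm{Id}+Q^{2d+1}Y(s)^\top Y(s)$ and $h(s)=Q^{-2}\Theta(s)g(t,s)$. The matrix $\Theta$ does not decrease Euclidean norms in any exterior power, and $\det\Theta\gg Q^{2d+1}$ on $I$. So (T4) applies with $\eta\gg1$.

A vector of $\Lambda(t,s)$ as in the definition of $\mathcal E(Q)$ gives a nonzero vector of $h(s)\mathbb Z^d$ of norm $O(1/Q)$. This proves the bound for $\Lambda$.

For $\Lambda^*$, use $g^{-\top}$ and $YY^\top$ instead. The hypothesis is unchanged, because $|g^{-\top}w|=|g(*w)|$, where $*$ is the Hodge star. ∎

The next lemma is the covering argument of Dani–Margulis linearization [DM].

**Lemma 11.** *Let $(F_v)$ be countably many continuous good functions on a compact interval $J$, each with $\sup_JF_v\ge1$. Suppose that at each point of a measurable set $E\subset J$, at most $d$ of them are less than $1$. Then, for $0<\varepsilon<1$,*
$$|\{s\in E:F_v(s)<\varepsilon\text{ for some }v\}|\le2dc\,\varepsilon^\alpha|J|.$$

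*Proof.* Consider the pairs $(v,J')$, where $J'$ is a component of $\{F_v<1\}$ that meets $E$. For each pair, $\sup_{J'}F_v=1$.

Suppose a point $s$ lies in $2d+1$ of these intervals. Then $d+1$ of them contain a point of $E$ weakly on the same side of $s$. Choose one such point in each. The one nearest to $s$ lies in all $d+1$ intervals, a contradiction.

So the total length of the intervals is at most $2d|J|$. Apply goodness on each of them. ∎

**Proposition 12.** *Let $t_i\to\infty$, and let $J_i\subset I$ be compact intervals with $e^{\kappa t_i}|J_i|\to\infty$. Suppose that*
$$\inf_{v\in\mathcal O}H_{t_i,J_i}(v)\to\infty\quad\text{for every family }\mathcal O.$$
*Then the law of $\Lambda(t_i,s)$, for $s$ uniform in $J_i$, converges to $\mu_X$.*

*Proof.* Let $\nu_i$ be the law of $(s,\Lambda(t_i,s))$. By Lemma 10 these measures are tight. Pass to a subsequence converging to a probability measure $\nu$. By (5) and the assumption on $|J_i|$, the measure $\nu$ is invariant under the flow
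$$(s,\Lambda)\mapsto(s,u(h\xi(s))\Lambda),\qquad h\in\mathbb R.$$

Say that $v$ is *killed* at $(s,g)$ if $Y(s)\cdot(g\cdot v)=0$. The number of killed elements of a $\Gamma$-invariant set depends only on $(s,g\Gamma)$.

**(a) At $\nu$-almost every point, no nonzero integer vector or covector is killed.** A point where one is killed lies in $\mathcal E(Q)$ for all large $Q$. But $\nu(\mathcal E(Q))\ll Q^{-\alpha}$, by Lemma 10 and openness.

**(b) Let $\mathcal O$ be $\mathcal O_P$ or $\mathcal S_D$. If almost everywhere at most $d$ elements of $\mathcal O$ are killed, then almost everywhere none is.** Fix $R>0$ and $0<\varepsilon<1$. For $\delta>0$ put
$$F_v(s,g)=\max\big(\varepsilon R^{-1}|g\cdot v|,\ \delta^{-1}|Y(s)\cdot(g\cdot v)|\big).$$
Let $\mathcal U_\delta\subset I\times X$ be the set where some $F_v$ is less than $\varepsilon$ and at most $d$ of the $F_v$ are at most $1$. It is open, by discreteness of $\mathcal O$.

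Lemma 11 gives $\nu_i(\mathcal U_\delta)\ll\varepsilon^\alpha$ for large $i$, and so $\nu(\mathcal U_\delta)\ll\varepsilon^\alpha$. Almost every point with a killed $v$ satisfying $|g\cdot v|<R$ lies in $\mathcal U_\delta$ for all small $\delta$. By Fatou's lemma these points have measure $O(\varepsilon^\alpha)$. Let $\varepsilon\to0$, and then $R\to\infty$.

**(c) Almost everywhere, every killed rational matrix is scalar.** Work at a point satisfying (a). If $M$ is killed, then $N=g\cdot M$ commutes with $e_0\xi$. So $\xi N=\theta(M)\xi$ for a real number $\theta(M)$.

The map $\theta$ is a homomorphism on the $\mathbb Q$-algebra of killed rational matrices. It is injective: if $\theta(M)=0$, every vector of $M\mathbb Q^d$ is killed, so $M=0$.

Hence at most $\deg P\le d$ elements of $\mathcal O_P$ are killed. By (b), almost everywhere no field matrix is killed. By injectivity again, a nonscalar killed rational matrix would have irreducible minimal polynomial, so a multiple of it would be a field matrix. This proves (c).

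**(d) Almost everywhere, no nondegenerate integral alternating form is killed.** If $\Omega,\Omega'\in\mathcal S_D$ are killed, so is the matrix $\Omega^{-1}\Omega'$. By (c) and equality of determinants, $\Omega'=\pm\Omega$. Now apply (b).

Take a point $(s,g\Gamma)$ satisfying (a), (c) and (d). Let $\mathfrak h$ be the rational Lie algebra given by (T1) for $U=\exp(\mathbb RY(s))$. It contains the rank-one nilpotent matrix $Y'=g^{-1}Y(s)g$.

A $Y'$-invariant subspace either lies in $\ker Y'$ or contains $\operatorname{im}Y'$. So, by (a), $\mathfrak h$ has no proper nonzero rational invariant subspace. By (c), its rational commutant is $\mathbb Q$. It is therefore absolutely irreducible.

If $\mathfrak h$ were symplectic, its invariant alternating forms would form a line defined over $\mathbb Q$, contrary to (d). By (T2), $\mathfrak h=\mathfrak{sl}_d$.

Thus, for $f\in C_c(X)$ and $\nu$-almost every $(s,\Lambda)$,
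$$\frac1T\int_0^Tf(u(h\xi(s))\Lambda)\,dh\to\mu_X(f).$$
Integrating against the invariant measure $\nu$ shows that its projection to $X$ is $\mu_X$. ∎

## 7. Proofs of Theorem 1 and Corollary 5

We first show:
$$\text{if (S) and (F) do not recur and }\Delta(t_i)\to\infty,\ t_i\to\infty,\text{ then }\mu_{t_i}\to\mu_X.\tag{9}$$

Apply Proposition 12 with $J_i=I$. Its hypothesis holds for $\mathcal D$ by assumption, and for each $\mathcal O_P$ by Lemma 7.

Suppose it fails for some $\mathcal S_D$. Then $d$ is even, and (4) gives a form $\Omega$ of determinant $D$ annihilated by all $Y_\eta$, $\eta\in\Xi$. This means $\eta\wedge\Omega(e_0,\cdot)=0$. As $\Omega(e_0,\cdot)\ne0$, we get $\dim L=\dim\Xi=1$. So (S) recurs, a contradiction. This proves (9).

*Proof of Theorem 1.* If (V) does not recur, then $\Delta_1(t)\to\infty$. In particular $L$ lies in no rational hyperplane, and Lemma 8 gives $\Delta(t)\to\infty$. Now apply (9).

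Similarly, $\liminf\Delta_1>0$ implies $\liminf\Delta>0$. Tightness then follows from (T4) with $h=g(t,\cdot)$. The converses were proved in Section 3. ∎

*Proof of Corollary 5.* A hyperplane is a line only when $d=3$, so (S) never holds. Since $d<2n$, Proposition 3(a) shows that (F) does not recur.

The vectors $\tilde x$, $x\in L$, have a one-dimensional annihilator. So, for decomposable $w$ of degree $2\le k\le n$, the quantity $h^+(0)$ of Lemma 8 is nonzero. By compactness of the Grassmannian, $h^+(0)\gg|w|$. Hence $\Delta(t)\gg\min(\Delta_1(t),e^{\rho t})$.

After relabelling coordinates, $L$ has equation $x_n=b_0+\sum_{1\le j<n}b_jx_j$. Suppose $\Delta_1$ is bounded on $[0,\infty)$. For each large integer $t$ we obtain an integer $q$ with $0<q\ll e^{r_nt}$ and $\langle qb_j\rangle\ll e^{-t}$ for all $j$.

The resulting approximations $p/q$ and $p'/q'$ to $b_j$ at times $t$ and $t+1$ satisfy $|pq'-p'q|\ll e^{(r_n-1)t}$. So they are eventually equal, and $b_j\in\mathbb Q$.

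Thus, if $L$ is irrational, there is a sequence $t_i\to\infty$, depending only on $L$ and the weights, with $\Delta(t_i)\to\infty$. By (9) and Section 4, $\mu_{t_i}\to\mu_X$ for every absolutely continuous $\lambda$.

Let $V\subset X$ be open and nonempty. The set of $s$ whose orbit eventually avoids $V$ is null, since otherwise we could choose $\lambda$ concentrated on it. A countable basis of $X$ now gives density of almost every orbit. Finally, the orbit of a Dirichlet improvable point eventually avoids a neighbourhood of $\mathbb Z^d$. ∎

## 8. Proof of Theorem 2

It remains to prove $(4)\Rightarrow(1)$. We need a quantitative version of part (c) of the proof of Proposition 12.

**Lemma 13.** *Fix $P$. Let $Q$ be large, and let $(s,g\Gamma)\notin\mathcal E(Q)\cup\mathcal E(Q^{3d})$. Then at most $d$ matrices $M\in\mathcal O_P$ satisfy*
$$|g\cdot M|\le Q,\qquad|Y(s)\cdot(g\cdot M)|\le Q^{-10d^2}.$$

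*Proof.* Put $\delta=Q^{-10d^2}$, $N=g\cdot M$ and $\Lambda=g\mathbb Z^d$. Row $0$ of $[Y(s),N]$ is $\xi N-N_{00}\xi$. Since $P(N)=0$, we get $|P(N_{00})|\ll Q^d\delta$. So $|\xi N-\theta\xi|\ll Q^d\delta$ for some root $\theta$ of $P$.

Suppose two distinct matrices $N,N'$ give the same root. Nonzero vectors of $\Lambda^*$ have norm $\gg Q^{-2d}$. By Mahler's transference theorem, $\Lambda$ has $d$ independent vectors of norm $\ll Q^{2d}$.

Applying $N-N'$ to one of them gives a nonzero $v\in\Lambda$ with
$$|v|\ll Q^{2d+1},\qquad|Y(s)v|\ll Q^{3d-10d^2}.$$
For large $Q$ this puts $(s,\Lambda)$ in $\mathcal E(Q^{3d})$, a contradiction. ∎

Assume condition (4) of Theorem 2. For $t\ge1$, take the coarsest dyadic partition of $I$ whose intervals have length at most $e^{-\kappa t+\sqrt t}$. These partitions refine as $t$ increases. Ignoring the countably many endpoints, let $J_t(s)$ be the closed interval of the partition that contains $s$.

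For a family $\mathcal O$ and $R\ge1$, put
$$\operatorname{Bad}(\mathcal O,R,s)=\{t\ge1:H_{t,J_t(s)}(v)\le R\text{ for some }v\in\mathcal O\}.$$
Steps 1–3 show that each of these sets has density zero for almost every $s$. Step 4 deduces genericity.

Suppose $H_{t,J_t(s)}(v)\le R$. By (5), the polynomial $h\mapsto u(h\xi(s))g(t,s)\cdot v$ is $O(R)$ on an interval of length $\asymp e^{\sqrt t}$ containing $0$. Its degree is at most two, so
$$|Y(s)\cdot(g(t,s)\cdot v)|\ll Re^{-\sqrt t}.\tag{10}$$
The constant here is independent of $R$.

Call $t$ *regular* if $\Delta(t)>e^{\sqrt t}$. By Lemma 9, regular times have density one. Put $Q=Q_t=\exp(t^{1/4})$ and
$$E_t=\{s\in I:(s,\Lambda(t,s))\in\mathcal E(Q)\cup\mathcal E(Q^{3d})\}.$$
By Lemma 10, $|E_t|\ll Q^{-\alpha}\ll t^{-2}$ for large regular $t$.

Fubini's theorem gives the following principle for jointly measurable sets $B_t\subset I$.

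> $(*)$ If $|B_t|\ll t^{-2}$ for large regular $t$, then $\{t:s\in B_t\}$ has density zero for almost every $s$.

Below, constants may depend on $R$ and on the family.

### Step 1: the family $\mathcal D$

Let $t\in\operatorname{Bad}(\mathcal D,R,s)$. Write $\Lambda=\Lambda(t,s)$ and $Y=Y(s)$, and use Euclidean norms $\|\cdot\|$. By (10), $\Lambda$ has a nonzero decomposable multivector $w$, of degree between $1$ and $n$, with $\|w\|\ll1$ and $\|Y\cdot w\|\ll e^{-\sqrt t}$.

Let $W$ be its subspace, and put $\beta_1=\|\xi|_W\|$ and $\beta_2=\operatorname{dist}(e_0,W)$. Take an orthonormal basis $b_1,\dots,b_k$ of $W$ with $b_2,\dots,b_k\in\ker\xi$. Then
$$\|Y\cdot w\|=\|w\|\,|\xi b_1|\,\|e_0\wedge b_2\wedge\dots\wedge b_k\|\ge\beta_1\beta_2\|w\|.$$
So $\beta=\min(\beta_1,\beta_2)\le1$ satisfies $\beta^2\|w\|\ll e^{-\sqrt t}$.

Both $\Lambda\cap W$ and $\Lambda^*\cap W^\perp$ have covolume at most $\|w\|$. Apply Minkowski's theorem to the first if $\beta=\beta_1$, and to the second otherwise. We get a nonzero $v$ with $|v|\ll\|w\|^{1/d}\ll1$ and
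$$|Y\cdot v|\ll\beta\|w\|^{1/d}\le(\beta^2\|w\|)^{1/d}\ll e^{-\sqrt t/d}.$$
Hence $s\in E_t$ if $t$ is large. Apply $(*)$.

### Step 2: the families $\mathcal O_P$

Put $A=2/\alpha$. Call $M\in\mathcal O_P$ *small at time $t$* if $H_{t,I}(M)<t^A$.

**2a. Matrices that are not small.** For these matrices consider
$$F_M(s)=\max\big(t^{-A}|g(t,s)\cdot M|,\ Q^{10d^2}|Y(s)\cdot(g(t,s)\cdot M)|\big).$$
Each has supremum at least $1$ on $I$. For large $t$, Lemma 13 shows that at most $d$ of them are less than $1$ at any point of $I\setminus E_t$.

If $H_{t,J_t(s)}(M)\le R$, then $F_M(s)\ll t^{-A}$ by (10). By Lemma 11, for large regular $t$ this happens for a set of $s$ of measure $O(t^{-2})$. By $(*)$, we need only consider small matrices from now on.

**2b. Entries with nonzero exponent.** *Outside a set of times of density zero, the following holds for every $M$ that is small at time $t$: all entries of $g(t,s)\cdot M$ with nonzero exponent have modulus at most $1$ on $I$.*

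Divide $[T,2T]$ into windows of length $\asymp T^{1/5}$. Windows containing no regular time have total length $o(T)$.

Consider a window containing a regular time $t_0$. If $M$ is small at some time in this window, then, for large $T$,
$$H_{t_0,I}(M)\le(2T)^Ae^{O(T^{1/5})}\le Q_{t_0}.$$
Choose $s\notin E_{t_0}$. By (10) with $R=Q_{t_0}$ and Lemma 13, there are at most $d$ such matrices.

For each of them, the supremum over $I$ of the modulus of an entry with exponent $\chi\ne0$ has the form $be^{\chi t}$. It lies in $[1,(2T)^A]$ only during a time interval of length $O(\log T)$. So the exceptional times occupy a proportion $O(T^{-1/5}\log T)$ of the window. This proves 2b.

**2c. The first column.** *For almost every $s$ there is $C(s)$ with the following property. If $t$ is large, $M$ is small at time $t$, and $|g(t,s)\cdot M|\le R$, then $|M_{k0}|\le C(s)$ for all $k\ge1$ with $r_k\le r_*$.*

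By (6), $M_{k0}=0$ if $r_k<r_*$, and $|M_{k0}|\ll t^A$ if $r_k=r_*$.

Suppose first that some $r_j>r_*$, and let $r_k=r_*$. By (1), the integral affine form $M_{kj}-M_{k0}x_j$ has coefficients $O(t^A)$, and its norm $\|\cdot\|_L$ is $O(t^Ae^{-(r_j-r_*)t})$. For large $t$, (7) forces its coefficients to vanish. So $M_{k0}=0$.

Suppose now that $r_*$ is the largest weight. Let $S=\{j:r_j=r_*\}$. Let $M'$ consist of the columns of $M$ with indices in $\{0\}\cup S$, and define
$$\Phi_{M'}(s)=\max_{k\ge1,\ j\in S}|M_{kj}-M_{k0}\phi_j(s)|.$$
By (1), $\Phi_{M'}(s)\le|g(t,s)\cdot M|$.

Some $\phi_j$ with $j\in S$ is nonconstant. So the entries of $M'$ outside row $0$ are $O(\sup_I\Phi_{M'})$. Row $0$ is then controlled by (6). Thus
$$|M'|\ll1+\sup\nolimits_I\Phi_{M'}\ll t^A.\tag{11}$$
Using (6) again, there is a constant $c_1>0$ such that, for a root $\theta$ of $P$,
$$\|\ell_j-\theta x_j\|_L\le e^{-t/2}\le\exp(-c_1|M'|^{1/A})\qquad(j\in\{0\}\cup S).\tag{12}$$

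Let $\mathcal M$ be the set of all $M'$ arising from matrices that are small at some large time. Suppose two distinct elements of $\mathcal M$ have the same $\theta$ and have norms in $[2^i,2^{i+1})$. By (12), a nonzero column $v$ of their difference satisfies
$$|v|\le2^{i+2},\qquad\|\tilde xv\|_L\le2\exp(-c_12^{i/A}).$$
For large $i$ this contradicts (7).

So each large dyadic range contains at most $d$ elements of $\mathcal M$, and
$$\sum_{M'\in\mathcal M}(1+|M'|)^{-\alpha}<\infty.$$
By goodness and (11),
$$|\{s\in I:\Phi_{M'}(s)\le R\}|\ll(1+|M'|)^{-\alpha}.$$
By Borel–Cantelli, almost every $s$ satisfies $\Phi_{M'}(s)\le R$ for only finitely many $M'\in\mathcal M$. This proves 2c.

**2d. Conclusion of Step 2.** Take $s$ as in 2c, and a large time $t$ as in 2b. Let $M$ be small at time $t$, with $|g(t,s)\cdot M|\le R$. We bound each entry of $g(t,s')\cdot M$ for $s'\in I$.

- Entries with nonzero exponent have modulus at most $1$, by 2b.
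- The entry $N_{00}$ is $O(1)$, by (6).
- If $r_j=r_k$, the entry $N_{kj}$ differs from its value at $s$ by $M_{k0}(\phi_j(s)-\phi_j(s'))$. This is zero if $r_j>r_*$, and is $O(C(s))$ otherwise.

So $H_{t,I}(M)\ll1+C(s)$. By Lemma 7, (F) holds at time $t$ with a constant depending only on $s$, $P$ and $R$. By hypothesis such times have density zero. Hence $\operatorname{Bad}(\mathcal O_P,R,s)$ has density zero for almost every $s$.

### Step 3: the families $\mathcal S_D$

Fix $s$ for which the conclusions of Steps 1 and 2 hold for all $P$ and all integers $R$.

*Claim.* For each $R'$, the set of $t$ at which some nonscalar integer matrix $M$ satisfies $H_{t,J_t(s)}(M)\le R'$ has density zero.

Only finitely many minimal polynomials can occur. The irreducible ones are covered by Step 2. Otherwise, evaluate a monic irreducible factor of the minimal polynomial at $M$. This gives an integer matrix $M_1$ of rank $k$, with $1\le k\le n$ and $H_{t,J_t(s)}(M_1)\ll_{R'}1$.

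Let $w,w'\in\mathcal D$ be the primitive multivectors of the image and kernel of $M_1$. The map $\bigwedge^kM_1$ is a nonzero integer multiple of $z\mapsto(z\wedge w')\,w$. Hence, for $g\in G$,
$$|gw|\,|gw'|\ll|g\cdot M_1|^k.$$
So one of $|g(t,\cdot)w|$ and $|g(t,\cdot)w'|$ is $O_{R'}(1)$ on at least half of $J_t(s)$. By goodness it is $O_{R'}(1)$ on all of $J_t(s)$. Step 1 now proves the claim.

Fix $K\ge1$. Suppose $t<t'\le t+K$ both lie in $\operatorname{Bad}(\mathcal S_D,R,s)$, with forms $\Omega$ and $\Omega'$. Since $J_{t'}(s)\subset J_t(s)$, the integer matrix $M=D\,\Omega^{-1}\Omega'$ satisfies $H_{t',J_{t'}(s)}(M)\ll_K1$.

By the claim, $M$ is scalar unless $t'$ lies in a set $\mathcal N_K$ of density zero. If $M$ is scalar, then $\Omega'=\pm\Omega$, and (2) gives
$$\big|g\big(\tfrac{t+t'}2,s\big)\cdot\Omega\big|\le Re^{-\rho(t'-t)/2}.$$
This form has determinant $D$. So $t'-t\le K_0$, where $K_0$ is independent of $K$.

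Thus $\operatorname{Bad}(\mathcal S_D,R,s)\setminus\mathcal N_K$ meets each interval of length $K$ in a set of diameter at most $K_0$. The upper density of $\operatorname{Bad}(\mathcal S_D,R,s)$ is therefore at most $K_0/K$. Let $K\to\infty$.

### Step 4: from local averages to orbits

For almost every $s$, the countably many sets $\operatorname{Bad}(\mathcal O,R,s)$, $R\in\mathbb N$, all have density zero. A diagonal argument gives a set $\mathcal T_s$ of density one that meets each of them in a bounded set.

Let $f\in C_c^\infty(X)$, and let $\bar f_t(s)$ be the mean of $f(\Lambda(t,\cdot))$ over $J_t(s)$. By Proposition 12, $\bar f_t(s)\to\mu_X(f)$ as $t\to\infty$ in $\mathcal T_s$. Hence, for almost every $s$,
$$\frac1T\int_1^T\bar f_t(s)\,dt\to\mu_X(f).\tag{13}$$

Put $\zeta_t(s)=f(\Lambda(t,s))-\bar f_t(s)$, and let $1\le t\le t'\le T$. On each interval of the partition at time $t'$, the function $\zeta_{t'}$ has mean zero and $\bar f_t$ is constant. By (5), the oscillation of $f(\Lambda(t,\cdot))$ on such an interval is $O(e^{-\kappa(t'-t)+\sqrt T})$. Therefore
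$$\Big|\int_I\zeta_t\zeta_{t'}\,ds\Big|\ll\min\big(1,e^{-\kappa(t'-t)+\sqrt T}\big),$$
and so
$$\int_I\Big|\frac1T\int_1^T\zeta_t(s)\,dt\Big|^2ds\ll T^{-1/2}.$$

This bound is summable along $T=i^3$. So $\frac1T\int_1^T\zeta_t\,dt\to0$ almost everywhere along these times. Since $\zeta_t$ is bounded and $(i+1)^3/i^3\to1$, the same holds as $T\to\infty$.

Combine this with (13), and let $f$ run through a countable set that is uniformly dense in $C_c(X)$. It follows that $\phi(s)$ is generic for almost every $s$. ∎

*Proof of Corollary 4.* For equal weights, $L$ is extremal exactly when $\omega(L)\le n$. Indeed, a solution of (V) with $C=e^{-\varepsilon t}$ has $q\neq0$ and satisfies $\|p+q\cdot x\|_L\le|q|^{-n(1+\varepsilon)}$. Solutions at arbitrarily large times give either infinitely many such vectors or an exact rational relation on $L$; in both cases $\omega(L)>n$. Conversely, infinitely many solutions with exponent $\omega>n$ contradict extremality at the times $t=b\log|q|$, for any fixed $b\in(n,\omega)$. Now combine Theorem 2 with Proposition 3(b). ∎
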